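# Aging of random hopping dynamics in mixed p-spin models on all exponential time scales

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the clock process of random hopping dynamics for mixed $p$-spin models, including the Sherrington–Kirkpatrick (SK) model. The result holds at every inverse temperature $\beta$, on every time scale $e^{\gamma N}$, almost surely in the disorder. Let $F$ be the limiting free energy. If $\gamma<\beta F'(\beta)$, the limit is a stable subordinator whose index $\alpha$ solves $F'(\alpha\beta)=\gamma/\beta$, and the dynamics ages according to the arcsine law. Otherwise the limit is linear. We also find the sharp threshold in the theorem of Ben Arous, Bovier and Černý. Beyond that threshold, the two-time overlap is governed by the Parisi measure at inverse temperature $\alpha\beta$.

## 1. Introduction and results

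### 1.1 The model

Let $\Sigma_N=\{-1,1\}^N$, with uniform measure $\pi$, Hamming distance $d$, and overlap $R=1-2d/N$. Set
$$H=\sum_{p\ge2}c_pH_p,\qquad H_p(\sigma)=N^{-(p-1)/2}\sum_{i_1,\dots,i_p}g_{i_1\dots i_p}\sigma_{i_1}\cdots\sigma_{i_p},$$
where the $g$'s are independent standard Gaussians, $\sum c_p^2=1$ and $\sum2^pc_p^2<\infty$. Then $\mathbb EH(\sigma)H(\sigma')=N\xi(R(\sigma,\sigma'))$ with $\xi(r)=\sum c_p^2r^p$. The pure $p$-spin model is $\xi(r)=r^p$, and the SK model is the case $p=2$.

Let $(Y_k)$ be simple random walk on $\Sigma_N$, independent of $H$, with any initial law. Let $(e_k)$ be independent mean-one exponential variables. The clock process and the random hopping dynamics are
$$S_N(k)=\sum_{j<k}e_je^{\beta H(Y_j)},\qquad X(t)=Y_k\quad\text{for }S_N(k)\le t<S_N(k+1).$$
We write $\mathbb P,\mathbb E$ for the disorder and $P,E$ for all other randomness. For $0<\alpha\le1$, let $V_\alpha$ be the subordinator with $Ee^{-\lambda V_\alpha(t)}=e^{-t\lambda^\alpha}$. In particular $V_1(t)=t$.

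### 1.2 The best previous results

Put
$$r_N=N^{1/2}e^{N\gamma^2/2\beta^2},\qquad \bar S_N(t)=e^{-\gamma N}S_N(\lfloor r_Nt\rfloor).$$
Ben Arous, Bovier and Černý [3] treated pure models with $p\ge3$ in the range
$$0<\gamma<\min(\beta^2,\zeta(p)\beta),\tag{1}$$
where $\zeta(p)$ is a second-moment threshold, with $\zeta(3)\approx1.029$. They proved that, conditionally on $Y$, $\bar S_N$ converges to $V_{\gamma/\beta^2}(K\,\cdot)$, and they deduced arcsine aging. They suggested that the SK model belongs to a different universality class.

Bovier and Gayrard [7] proved these results conditionally on $H$, in the same range (1). Their convergence is almost sure for $p>4$ and in probability for $p=3,4$.

For the SK model, aging of this dynamics was known on subexponential scales [4, 8]. The full range of scales was known for the random energy model, whose energies are independent; see [12] and the references there. I know of no earlier result on exponential scales for the SK model, or for $p$-spin models outside (1).

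### 1.3 Static input

We use the following published facts. If $\sum2^p\beta_p^2<\infty$, then $N^{-1}\log\pi(e^{\sum\beta_pH_p})$ converges almost surely to the Parisi formula $\mathcal F((\beta_p))$ [16, 15]. This formula has a unique minimizer $\mu^{\rm P}$, a probability measure on $[0,1]$ [2]. By [15, Theorem 3.7],
$$\partial\mathcal F/\partial\beta_p=\beta_p\Big(1-\int r^p\,d\mu^{\rm P}\Big).\tag{2}$$

Let $Z_N(t)=\pi(e^{tH})$, let $G_t$ be the Gibbs measure, and let $F(t)=\mathcal F((tc_p))$, with Parisi measure $\mu_t^{\rm P}$. Convexity, (2), and the interpolation bound $|\mathcal F((\beta_p))-\mathcal F((\beta_p'))|\le\sum|\beta_p^2-\beta_p'^2|$ give
$$F'(t)=t\Big(1-\int\xi\,d\mu_t^{\rm P}\Big)\in[0,t].$$
So there is a critical value $\beta_c$ with $F(t)=t^2/2$ for $t\le\beta_c$ and $F(t)<t^2/2$ for $t>\beta_c$. In our normalization, $\beta_c=2^{-1/2}$ for SK, and $\beta_c\approx1.085$ for $p=3$ [10].

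### 1.4 New results

We will see that $F'$ is strictly increasing. Given $\beta,\gamma>0$, define
$$h=\frac\gamma\beta,\qquad I=\max_{0\le t\le\beta}\,(th-F(t))>0,\qquad b=\text{the maximizer},\qquad\alpha=\frac b\beta.$$
If $\gamma<\beta F'(\beta)$, then $F'(b)=h$ and $0<\alpha<1$. Otherwise $\alpha=1$. Processes converge in the Skorokhod $M_1$ topology unless stated otherwise.

**Theorem 1 (all models and all scales).** For every $\xi$ and all $\beta,\gamma>0$ there are numbers $a_N=a_N(H)$ such that, $\mathbb P$-almost surely, $N^{-1}\log a_N\to I$ and
$$e^{-\gamma N}S_N(\lfloor a_N\,\cdot\rfloor)\Longrightarrow V_\alpha\qquad\text{under }P.$$

The next theorem replaces $\zeta(p)$ in (1) by the optimal constant.

**Theorem 2 (the deterministic normalization).** In (a) and (b), assume $0<\gamma<\min(\beta^2,\beta_c\beta)$, so that $b=\gamma/\beta$ and $\alpha=\gamma/\beta^2$. Let
$$K=\frac{\Gamma(1-\alpha)}{b\sqrt{2\pi}}\,E\big[(e_0+W)^\alpha-W^\alpha\big],\qquad W=\sum_{j\ge1}e_je^{\beta U_j},$$
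where $U$ is a random walk started at $0$ with steps of law $\mu_*=\mathcal N(-2b\xi'(1),4\xi'(1))$.

**(a)** If $c_2=0$, then $\bar S_N\Rightarrow V_\alpha(K\,\cdot)$. This holds almost surely conditionally on $H$, and also almost surely conditionally on $Y$.

**(b)** For the SK model, $r_N/a_N-KZ_N(b)/\mathbb EZ_N(b)\to0$ in probability. Almost surely conditionally on $Y$, $\bar S_N\Rightarrow V_\alpha(K\mathcal Z\,\cdot)$. Here $\mathcal Z$ is independent of $V_\alpha$ and log-normal, with mean $1$ and $\operatorname{Var}\log\mathcal Z=-\frac12\log(1-2b^2)$.

**(c)** For every $\xi$, if $\beta_c\beta<\gamma<\beta^2$, then $\bar S_N(t)\to0$ in probability for every $t$.

For $t,s>0$, define
$$R_N(t,s)=R\big(X(te^{\gamma N}),X((t+s)e^{\gamma N})\big),\qquad \mathsf A=\frac{\sin\pi\alpha}\pi\int_0^{t/(t+s)}u^{\alpha-1}(1-u)^{-\alpha}\,du.$$
Let $J(r)=\frac{1+r}2\log(1+r)+\frac{1-r}2\log(1-r)$.

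**Theorem 3 (aging).** Let $0<\gamma<\beta F'(\beta)$.

**(a)** There is $r_*\in(0,1)$ with $J(r_*)=I$. Almost surely, $P(R_N(t,s)\ge r)\to\mathsf A$ for every $r\in(r_*,1)$.

**(b)** If $\gamma<\beta_c\beta$, then almost surely the $P$-law of $R_N(t,s)$ converges to $\mathsf A\delta_1+(1-\mathsf A)\delta_0$.

**(c)** For every $p$ with $c_p\ne0$,
$$\mathbb EE\,[R_N(t,s)^p]\to\mathsf A+(1-\mathsf A)\int r^p\,d\mu_b^{\rm P}.$$
In particular, suppose the model is generic, meaning that $1$ and the $r^p$ with $c_p\neq0$ span a dense subspace of $C[-1,1]$. Then the averaged law of $R_N(t,s)$ converges to $\mathsf A\delta_1+(1-\mathsf A)\mu^{\rm P}_{\alpha\beta}$.

As in [3, 7], these results concern random hopping dynamics. We make no claim about Metropolis dynamics.

### 1.5 Method and credit

The main step is Theorem 6. It states that, for fixed disorder, the density of states near energy $NF'(b)$ is proportional to $e^{-bx}$ on scale one, even in the spin glass phase. For linear Hamiltonians, related results on order-one energy statistics appear in [11]. Our proof uses a detailed balance relation for the empirical law of single-flip energy changes.

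Concentration of such relations underlies the pseudo-likelihood results of Chatterjee [9]. We need exponential bounds, and obtain them from forward and backward martingales in the spirit of Lyons and Zheng [14]. Hypercontractivity then replaces the Gaussian comparison of [3]. Cutting the path into blocks follows [3, 7].

The positive constants $c,C$ may change from line to line and never depend on $N$.

## 2. Three properties of the landscape

Let $\sigma^i$ be $\sigma$ with spin $i$ flipped, and set
$$\Delta_i(\sigma)=H(\sigma^i)-H(\sigma),\qquad\mu_\sigma=\frac1N\sum_i\delta_{\Delta_i(\sigma)}.$$
Let $\mathcal W$ be the $L^1$-Wasserstein distance.

**Lemma 4.** Almost surely, the following hold.

- **(A)** $N^{-1}\log Z_N(t)\to F(t)$ for all $t\ge0$, where $F$ is differentiable and $F'(0)=0$.
- **(B)** There is $L$ such that, for large $N$ and all $\sigma,\sigma'$, we have $\int x^2d\mu_\sigma\le L^2$ and $\mathcal W(\mu_\sigma,\mu_{\sigma'})\le L\sqrt{d(\sigma,\sigma')/N}$.
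- **(C)** Let $\mathcal L$ be the set of subsequential limits of sequences $\mu_{\sigma_N}$ with $\sigma_N\in\Sigma_N$. No $\mu\in\mathcal L$ is supported on a set $a\mathbb Z$, $a\ge0$.

*Proof.* Property (A) follows from §1.3, applied at rational $t$, and convexity.

(B) Write $\Delta_i=-2\sigma_i\partial_iH$, where $\partial_i$ is the discrete derivative. On a monomial, $\partial_i$ either deletes one factor $\sigma_i$ or gives zero. For a unit vector $v$, Cauchy–Schwarz therefore gives
$$\operatorname{Var}\big(v\cdot(\partial H_p(\sigma)-\partial H_p(\sigma'))\big)\le\frac p{N^{p-1}}\sum_{i_1,\dots,i_p}\sum_{l=1}^pv_{i_l}^2\Big(\prod_{k\ne l}\sigma_{i_k}-\prod_{k\ne l}\sigma'_{i_k}\Big)^2.$$
The right side equals $2p^2(1-R^{p-1})\le4p^3d/N$. Similarly, $\operatorname{Var}(v\cdot\partial H_p(\sigma))\le p^2$.

Sum over $p$, and take a union bound over $\sigma,\sigma'$ and a $\frac12$-net of the sphere with at most $5^N$ points. By Borel–Cantelli, for large $N$ and all $\sigma,\sigma'$,
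$$|\partial H(\sigma)|\le C\sqrt N,\qquad|\partial H(\sigma)-\partial H(\sigma')|\le C\sqrt{d(\sigma,\sigma')}.$$
The first bound controls the second moment of $\mu_\sigma$. For the Wasserstein bound, note that
$$\sum_i|\Delta_i(\sigma)-\Delta_i(\sigma')|\le2\sum_i|\partial_iH(\sigma)-\partial_iH(\sigma')|+4\sum_{i:\sigma_i\ne\sigma'_i}|\partial_iH(\sigma)|\le6C\sqrt{Nd}.$$

(C) Fix $p$ with $c_p\ne0$, and keep only its monomials with distinct indices. For large $N$,
$$\operatorname{Var}\Big(\sum_iv_i\Delta_i(\sigma)\Big)\ge\frac{4c_p^2p!}{N^{p-1}}\sum_{|S|=p}\Big(\sum_{i\in S}v_i\Big)^2\ge\frac{4c_p^2p!}{N^{p-1}}\binom{N-2}{p-1}|v|^2\ge c|v|^2.$$
So $(\Delta_i(\sigma))_i$ is distributed as $\sqrt c$ times a standard Gaussian vector, plus an independent vector. If $O\subset\mathbb R$ has Lebesgue measure at most a small constant $\delta$, then
$$\mathbb P\big(\exists\sigma:\mu_\sigma(O)\ge\tfrac12\big)\le4^N(C\delta)^{N/2}\le2^{-N}.$$
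Apply Borel–Cantelli to each such $O$ that is a finite union of open intervals with rational endpoints. Every $\mu\in\mathcal L$ then gives mass at most $\frac12$ to every finite set, and hence to every countable set. ∎

In Sections 3–5 we fix a realization of the disorder satisfying (A)–(C).

The set $\mathcal K=\{\mu:\int x^2d\mu\le L^2\}$ of probability measures is compact for $\mathcal W$, which induces the weak topology on it. The set $\mathcal L$ is closed in $\mathcal K$.

Under $E^\mu$, let $(U_j)$ be a random walk started at $0$ with step law $\mu$. Given the past, $H(Y_{j+1})-H(Y_j)$ has law $\mu_{Y_j}$. By (B) and successive optimal couplings, the walk $Y$ started at $\sigma$ can be coupled with a walk $U$ of step law $\mu_\sigma$ so that
$$E_\sigma\max_{j\le m}|H(Y_j)-H(\sigma)-U_j|\le Lm^{3/2}N^{-1/2}.\tag{3}$$

## 3. The density of states

In this section $b>0$ is arbitrary, $h=F'(b)$ and $I=bh-F(b)$. Call $\mu$ *balanced* if
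$$\int f(-x)\,\mu(dx)=\int e^{bx}f(x)\,\mu(dx)\tag{4}$$
for all compactly supported Lipschitz $f$. The identity then holds for all Borel $f\ge0$. Let $\mathcal L_b$ be the compact set of balanced elements of $\mathcal L$.

A balanced measure has symmetric support. By (C), for $\mu\in\mathcal L_b$, the finite sums of points of $\operatorname{supp}\mu$ therefore form a dense subgroup of $\mathbb R$.

**Lemma 5.** If $\mathcal U\supset\mathcal L_b$ is open in $\mathcal K$, then $G_b(\mu_\sigma\notin\mathcal U)\le e^{-cN}$ for large $N$.

*Proof.* Fix a compactly supported Lipschitz $f$ and put $\psi(x)=f(-x)-e^{bx}f(x)$. Then $\psi(x)+e^{bx}\psi(-x)=0$. Hence, under $G_b$, the variable $\psi(\Delta_i)$ has conditional mean zero given the spins other than $i$.

Run the stationary heat-bath chain for $G_b$ for $n=\lfloor\epsilon N\rfloor$ steps. Thus $\sigma(0)\sim G_b$, and $\sigma(k)$ arises from $\sigma(k-1)$ by resampling a uniformly chosen coordinate $i_k$. Let $\psi_k=\psi(\Delta_{i_k}(\sigma(k-1)))$.

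The variables $\psi_k-\mu_{\sigma(k-1)}(\psi)$ are bounded martingale differences. By reversibility, given $i_k,\sigma(k),i_{k+1},\dots,\sigma(n)$, the configuration $\sigma(k-1)$ is obtained from $\sigma(k)$ by resampling coordinate $i_k$. So the $\psi_k$ are themselves bounded martingale differences in reverse time. Two applications of Azuma's inequality give, for $\delta>0$,
$$P\Big(\Big|\sum_{k=1}^n\mu_{\sigma(k-1)}(\psi)\Big|>\frac{n\delta}2\Big)\le4e^{-c\delta^2n}.$$
For small $\epsilon$, (B) shows that every summand is within $\delta/2$ of $\mu_{\sigma(0)}(\psi)$. Thus $G_b(|\mu_\sigma(\psi)|>\delta)$ is exponentially small.

Now let $\mu\in\mathcal K\setminus\mathcal U$. If $\mu\notin\mathcal L$, some neighborhood of $\mu$ contains no $\mu_\sigma$ for large $N$. Otherwise $\mu$ is not balanced, and it has a neighborhood of the form $\{\mu':|\mu'(\psi)|>\delta\}$. Finitely many such neighborhoods cover $\mathcal K\setminus\mathcal U$. ∎

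Let $\mathcal G_N$ be the set of functions $g:\Sigma_N\to[0,1]$ with $|g(\sigma)-g(\sigma')|\le d(\sigma,\sigma')/N$. Set
$$q_N=\pi(H\ge hN),\qquad\nu_N=\pi(\,\cdot\mid H\ge hN),\qquad w(x)=\pi(x\le H<x+1).$$

**Theorem 6.** We have $q_N=e^{-NI+o(N)}$, and $\pi(H\ge hN+x)/q_N\to e^{-bx}$ for every $x\in\mathbb R$.

Moreover, let $u$ be continuous on $\mathbb R\times\mathcal K$, with $|u(x,\mu)|\le Ce^{bx-\epsilon|x|}$ for some $\epsilon>0$. Put $\bar u(\mu)=\int u(x,\mu)be^{-bx}dx$. Then
$$\sup_{g\in\mathcal G_N}\Big|q_N^{-1}\pi\big[g\,u(H-hN,\mu_\sigma)\big]-\nu_N\big[g\,\bar u(\mu_\sigma)\big]\Big|\to0.\tag{5}$$

*Proof.* Call a sequence $x_N$ *central* if $x_N=hN+o(N)$. Call it *populated* if, in addition, $w(x_N)\ge e^{-NI-o(N)}$. Given a populated sequence and $g_N\in\mathcal G_N$, let $M_N$ be the image of $\pi/w(x_N)$ under
$$\sigma\mapsto(H(\sigma)-x_N,\omega(\sigma)),\qquad\omega(\sigma)=(\mu_\sigma,g_N(\sigma))\in\Omega:=\mathcal K\times[0,1].$$

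*Step 1: local boundedness.* Fix $r>0$ and a nonzero Lipschitz function $\phi$ with $0\le\phi\le1_{[0,1)}$. The function
$$\Phi(x,\mu)=\sum_{j\ge1}2^{-j}E^\mu\phi(x+U_j)$$
is continuous. It is positive on $\mathbb R\times\mathcal L_b$, by the density of the subgroup noted above. Hence $\Phi\ge c$ on $[-r,r]\times\mathcal U$ for some open $\mathcal U\supset\mathcal L_b$. By stationarity of $\pi$ and (3), for large $N$,
$$w(x_N)\ge\sum_{j\ge1}2^{-j}E_\pi\phi(H(Y_j)-x_N)\ge\frac c2\,\pi(|H-x_N|\le r,\ \mu_\sigma\in\mathcal U).$$
For every open $\mathcal U\supset\mathcal L_b$, Lemma 5 gives
$$\pi(|H-x_N|\le r,\ \mu_\sigma\notin\mathcal U)\le Z_N(b)e^{-b(x_N-r)}e^{-cN}=o(w(x_N)).$$
So the $M_N$ are locally bounded, and every subsequential vague limit $M$ is carried by $\{\mu\in\mathcal L_b\}$.

*Step 2: identification of $M$.* Take $\chi\in C(\Omega)$ and $v,f\in C_c(\mathbb R)$. Under $P_\pi$, the pair $(Y_0,Y_1)$ is exchangeable. Apply this to
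$$\chi(\omega(Y_0))\,e^{b(H(Y_0)-x_N)}\,v(H(Y_0)-x_N)\,f(H(Y_1)-H(Y_0)).$$
By (B), $\chi(\omega(Y_1))-\chi(\omega(Y_0))\to0$ uniformly. Divide by $w(x_N)$ and use Step 1 to pass to the limit:
$$\int\chi(\omega)e^{bx}v(x)\int f(y)\mu(dy)\,dM=\int\chi(\omega)e^{bx}\int e^{by}v(x+y)f(-y)\mu(dy)\,dM.$$
By (4), the inner integral on the right equals $\int v(x-y)f(y)\mu(dy)$.

Disintegrate $e^{bx}M(dx,d\omega)=m_\omega(dx)\Lambda_0(d\omega)$, where the $m_\omega$ are Radon measures. Let $v$ and $f$ range over countable dense families. For almost every $\omega=(\mu,z)$, we get
$$\int f(y)\big[m_\omega(v(\cdot-y))-m_\omega(v)\big]\mu(dy)=0\qquad\text{for all }v,f.$$
The bracket is continuous in $y$, so it vanishes on $\operatorname{supp}\mu$. The translations that preserve $m_\omega$ form a closed subgroup containing $\operatorname{supp}\mu$, which must be $\mathbb R$. Thus $m_\omega$ is a multiple of Lebesgue measure, and
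$$M=e^{-bx}dx\otimes\Lambda(d\omega)\tag{6}$$
for a finite measure $\Lambda$. Since $M([0,1)\times\Omega)=1$, every populated sequence satisfies
$$w(x_N\pm1)/w(x_N)\to e^{\mp b}.\tag{7}$$

*Step 3: every central sequence $x_N$ is populated.* By (A) and Chernoff's bound, $H/N\to h$ in $G_b$-probability. By pigeonholing, there is a central sequence $x_N^0\in x_N+\mathbb Z$ with $G_b(x_N^0\le H<x_N^0+1)\ge1/(2N)$. This sequence is populated.

Let $\mathcal X_N$ be the set of $x\in x_N+\mathbb Z$ between $x_N^0$ and $x_N$, endpoints included, such that
$$w(x)\ge w(x_N^0)e^{-(b+1)|x-x_N^0|}.$$
Every sequence selected from the sets $\mathcal X_N$ is populated. So (7) implies that, for large $N$, $w(x\pm1)\ge e^{-(b+1)}w(x)$ for all $x\in\mathcal X_N$ simultaneously. Induction starting from $x_N^0$ gives $x_N\in\mathcal X_N$.

*Step 4: tails.* We claim that, for each $\epsilon>0$ and large $N$,
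$$w(hN+k)\le w(hN)e^{-bk+\epsilon|k|/2}\qquad\text{for all }k\in\mathbb Z.\tag{8}$$
There is $\delta>0$ such that, for large $N$,
$$|\log(w(x+1)/w(x))+b|\le\epsilon/2\qquad\text{whenever }|x-hN|\le\delta N.$$
Otherwise a diagonal choice would produce a central sequence violating (7). Iterating this bound gives (8) for $|k|\le\delta N$. For $|k|>\delta N$, use
$$w(hN+k)\le Z_N(b)e^{-b(hN+k)}\le w(hN)e^{-bk+o(N)}.$$

*Conclusion.* Take $x_N=hN$. By (8), vague convergence to (6) extends to continuous functions bounded by $Ce^{bx-\epsilon|x|}$. It also extends to their products with indicators of half-lines in $x$, since the $x$-marginal of $M$ has no atoms. This gives $q_N/w(hN)\to(1-e^{-b})^{-1}$ and the first two assertions.

By (6), the functions $z\,u(x,\mu)$ and $z\,\bar u(\mu)1_{x\ge0}$ have the same $M$-integral. As $g_N$ and the subsequence were arbitrary, (5) follows. ∎

We record three consequences.

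- The ratio limit determines $b$ from $F'(b)$. Hence $F'$ is strictly increasing.
- Therefore $bF'(b)-F(b)$ is strictly increasing in $b$. It is at most $\log2$, because $q_N\ge2^{-N}$ for large $N$. So it is strictly less than $\log2$.
- Since $1_{H\ge hN}\le e^{b(H-hN)}$, we have
$$\nu_N\le e^{o(N)}G_b.\tag{9}$$

## 4. One block

We return to the parameters of §1.4. Put
$$\tau=e^{\beta(H-hN)},\qquad\eta_k=e_k\tau(Y_k),\qquad\bar q_N=\pi(1\wedge\tau),\qquad\ell=N^4.$$
If $\alpha<1$, Theorem 6 gives, for every $\delta>0$,
$$\pi(\delta\wedge\tau)\sim q_N\,\delta^{1-\alpha}/(1-\alpha).\tag{10}$$
If $\alpha=1$, then for every $\delta>0$,
$$\pi(\tau>\delta)=o(\bar q_N).\tag{11}$$
Indeed, when $h=F'(\beta)$, Theorem 6 gives $\pi(\tau>\delta)=O(q_N)$ and $\bar q_N/q_N\to\infty$. When $h>F'(\beta)$, we have $\pi(\tau1_{\tau>\delta})/\pi(\tau)=G_\beta(\tau>\delta)\to0$, which also shows that $\bar q_N\sim\pi(\tau)$.

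For $\alpha=1$ we have $\bar q_N\le\pi(\tau)=e^{-NI+o(N)}$. So in all cases $\bar q_N=e^{-NI+o(N)}$, which is exponentially small.

Let $Q$ be the transition matrix of $Y$.

**Lemma 7.** Suppose $0\le\phi\le1$ and $\phi\le C_0\tau$. Then for large $N$ and all $m\ge0$,
$$\sum_{j=m+1}^\ell\pi(\phi\,Q^j\phi)\le C\bar q_N\big(e^{-cm}+\ell e^{-cN}\big).$$

*Proof.* The Walsh character indexed by $S$ is an eigenfunction of $Q$ with eigenvalue $1-2|S|/N$. With $\rho=e^{-2j/N}$, we have $|1-2|S|/N|^j\le\rho^{|S|}+\rho^{N-|S|}$.

Bonami's inequality [6] states that $\sum_S\rho^{|S|}\hat f(S)^2\le\|f\|_{1+\rho}^2$. Applying it to $\phi$ and to $\phi\prod_i\sigma_i$ gives
$$\pi(\phi Q^j\phi)\le2\|\phi\|_{1+\rho}^2\le2\pi(\phi)^{1+\tanh(j/N)}.$$
Now use $\pi(\phi)\le C\bar q_N\le e^{-cN}$ and $\tanh x\ge\frac12(1\wedge x)$. ∎

Start the walk from $\pi$. Let $B=\sum_{k<\ell}\eta_k$, let $k^*$ be the index of the largest summand, and let $Y^*=Y_{k^*}$. The *core* of the block consists of its steps with $|k-k^*|\le\sqrt N$.

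**Lemma 8.** If $\alpha<1$, then
$$E_\pi\sum_{k<\ell}(1\wedge\eta_k)1_{|k-k^*|>\sqrt N}=o(\ell q_N).$$

*Proof.* By (10), the terms with $\eta_k\le\delta$ contribute at most $C\ell q_N\delta^{1-\alpha}$ for large $N$. If $\eta_k>\delta$, then also $\eta_{k^*}>\delta$. So the remaining terms contribute at most
$$2\ell\sum_{\sqrt N<j\le\ell}\pi(\phi Q^j\phi),\qquad\phi=e^{-\delta/\tau}.$$
This is $o(\ell q_N)$ by Lemma 7. Let $\delta\to0$. ∎

For $\alpha<1$, $m\ge1$, and any $\mu$ with finite first moment, define
$$W_m=\sum_{j=1}^me_je^{\beta U_j},\qquad\kappa_m(\mu)=E^\mu\big[(e_0+W_m)^\alpha-W_m^\alpha\big]\in[0,1].$$
We need two properties of $\kappa_m$.

First, $\kappa_m$ is Lipschitz for $\mathcal W$. Indeed, the derivative of $(e_0+W)^\alpha-W^\alpha$ with respect to $\log W$ is bounded in absolute value by $W^\alpha(1\wedge e_0/W)\le e_0^\alpha$. Also, $\log W_m$ is $\beta$-Lipschitz in $(U_j)$ for the supremum norm.

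Second,
$$\inf_m\liminf_N\nu_N[\kappa_m(\mu_\sigma)]>0.\tag{12}$$
For balanced $\mu$, (4) gives $\int e^{bx/2}d\mu=\int\operatorname{sech}(bx/2)\,d\mu$. By (C) and compactness, this is at most some $\vartheta<1$ on $\mathcal L_b$. By subadditivity of $x^{\alpha/2}$, we get $E^\mu W_m^{\alpha/2}\le\sum_{j\ge1}\vartheta^j$. Thus $W_m$ is tight uniformly in $m$ and $\mu\in\mathcal L_b$. So $\kappa_m\ge c$ on $\mathcal L_b$, with $c$ independent of $m$. Lemma 5 and (9) now give (12).

Define
$$\Psi_N(\lambda,g)=E_\pi[(1-e^{-\lambda B})g(Y^*)],\qquad a_N=\ell/\Psi_N(1,1).$$

**Proposition 9.** For every $\lambda>0$, we have $a_N\Psi_N(\lambda,1)/\ell\to\lambda^\alpha$. The product $a_N\bar q_N$ stays bounded away from $0$ and $\infty$. If $\alpha<1$, then moreover
$$\lim_{m\to\infty}\limsup_{N\to\infty}\sup_{g\in\mathcal G_N}\Big|\frac{\Psi_N(\lambda,g)}{\ell q_N}-\Gamma(1-\alpha)\lambda^\alpha\,\nu_N[g\,\kappa_m(\mu_\sigma)]\Big|=0.\tag{13}$$

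*Proof.* Let $\phi_\lambda=\lambda\tau/(1+\lambda\tau)$ and
$$A_m(g)=E_\pi\Big[g(Y_0)\phi_\lambda(Y_0)\prod_{j=1}^m(1-\phi_\lambda(Y_j))\Big].$$
For $m\le m'<\ell$, we have $0\le A_m(g)\le C\bar q_N$ and
$$0\le A_m(g)-A_{m'}(g)\le\sum_{j=m+1}^\ell\pi(\phi_\lambda Q^j\phi_\lambda).\tag{14}$$
We use the telescoping identity
$$1-e^{-\lambda B}=\sum_{k<\ell}(1-e^{-\lambda\eta_k})\exp\Big(-\lambda\sum_{k<j<\ell}\eta_j\Big).\tag{15}$$

*Case $\alpha=1$.* By (15) and stationarity, $\Psi_N(\lambda,1)=\sum_{m<\ell}A_m(1)$. By (11), $A_0(1)=\pi(\phi_\lambda)\sim\lambda\bar q_N$, and $\pi(\phi_\lambda Q^j\phi_\lambda)\le\pi(\phi_\lambda^2)=o(\bar q_N)$. Together with Lemma 7, this shows that the sum in (14) with $m=0$ is $o(\bar q_N)$. Hence $\Psi_N(\lambda,1)\sim\lambda\ell\bar q_N$.

*Case $\alpha<1$.* Multiply (15) by $g(Y^*)$, and replace $g(Y^*)$ by $g(Y_k)$ in the $k$th term. In the core these differ by at most $N^{-1/2}$. Outside the core, use Lemma 8. Uniformly in $g$, we obtain
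$$\Psi_N(\lambda,g)=\sum_{m<\ell}A_m(g)+o(\ell q_N).$$
For fixed $m$, (3) gives $A_m(g)=\pi[g\,u(H-hN,\mu_\sigma)]+O(N^{-1/2}q_N)$, where
$$u(x,\mu)=E^\mu\big[e^{-\lambda e^{\beta x}W_m}-e^{-\lambda e^{\beta x}(e_0+W_m)}\big]\le1\wedge\lambda e^{\beta x}.$$
Since $\int(1-e^{-ye^{\beta x}})be^{-bx}dx=\Gamma(1-\alpha)y^\alpha$, we have $\bar u=\Gamma(1-\alpha)\lambda^\alpha\kappa_m$. Now (5), (14) and Lemma 7 prove (13). The other assertions follow from (10), (12) and (13). ∎

Let $\alpha<1$. Define probability measures on $\Sigma_N$ by
$$\rho_N(g)=\frac{\Psi_N(1,g)}{\Psi_N(1,1)},\qquad\nu_{N,m}(g)=\frac{\nu_N[g\,k_m(\mu_\sigma)]}{\nu_N[k_m(\mu_\sigma)]},\qquad k_m=\kappa_m+\frac1m.$$
Write $\|\rho-\rho'\|_*=\sup_{g\in\mathcal G_N}|\rho(g)-\rho'(g)|$. By (12) and (13),
$$\sup_{g\in\mathcal G_N}\Big|\frac{a_N}\ell\Psi_N(\lambda,g)-\lambda^\alpha\rho_N(g)\Big|\to0,\tag{16}$$
$$\lim_m\limsup_N\|\rho_N-\nu_{N,m}\|_*=0,\qquad\nu_{N,m}\le2m\,\nu_N.\tag{17}$$
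For Lipschitz $f$ and probability measures $\rho_i,\rho_i'$, replacing one factor at a time gives
$$|(\rho_1\otimes\rho_2)(f(R))-(\rho_1'\otimes\rho_2')(f(R))|\le C_f\big(\|\rho_1-\rho_1'\|_*+\|\rho_2-\rho_2'\|_*\big).\tag{18}$$

## 5. The clock and the two-time overlap

### 5.1 Independent blocks

Divide the steps into periods of length $\ell'=\ell+N^3+1$. Let $\theta_i$ be independent fair bits. Block $i$ consists of the $\ell$ steps starting at $(i-1)\ell'+N^3+\theta_i$. The bits remove the parity constraint. Steps outside the blocks are called *gap steps*.

All eigenvalues of $Q$ other than $\pm1$ have modulus at most $1-2/N$. So, for large $N$ and $k\ge N^3$, we have $Q^k(\sigma,\cdot)\le3\pi$, and $\frac12(Q^k+Q^{k+1})(\sigma,\cdot)$ is within $e^{-N^2}$ of $\pi$ in total variation. Therefore the first $n$ blocks, with their holding times, can be coupled with independent stationary blocks so that
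$$P(\text{the two families differ})\le ne^{-N^2}.\tag{19}$$

Next we show that the gaps are negligible. With $t=h\wedge\beta$, we have $\mathbb E[1\wedge\tau(\sigma)]\le e^{N(t^2/2-th)}\le e^{-cN}$. Since $Y$ is independent of $H$, Borel–Cantelli gives, almost surely,
$$\sum_{k\le N^3}E[1\wedge\tau(Y_k)]\to0.$$
We assume that our realization has this property too. Each later step satisfies $E[1\wedge\eta_k]\le3\bar q_N$. In each period, the gap steps lie in a deterministic set of $N^3+2$ positions. So, with $n_N=a_N/\ell'$ and any fixed $t_0$,
$$E\sum_{\text{gap steps in periods }i\le t_0n_N}(1\wedge\eta_k)\le o(1)+Ca_N\bar q_N/N\to0.\tag{20}$$

### 5.2 Proof of Theorem 1

Proposition 9 gives $N^{-1}\log a_N\to I$. Let $(B_i,Y_i^*)$ come from the independent blocks, and let $T_i=B_1+\dots+B_i$. By Proposition 9, $n_N(1-Ee^{-\lambda B_1})\to\lambda^\alpha$. The functional limit theorem for row-wise i.i.d. arrays [13, Chapter 16] gives
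$$T_{\lfloor n_N\cdot\rfloor}\Longrightarrow V_\alpha\quad\text{in the }J_1\text{ topology}.\tag{21}$$
By (19) and (20), with probability tending to one, $e^{-\gamma N}S_N(\lfloor a_Nt\rfloor)$ lies between $T_{\lfloor n_Nt\rfloor}$ and $T_{\lfloor n_Nt\rfloor+1}+o(1)$. So the finite-dimensional distributions converge. For nondecreasing processes this implies $M_1$ convergence, as in [3, §5.2]. ∎

### 5.3 The overlap

**Proposition 10.** If $\alpha<1$, then for every Lipschitz $f$,
$$Ef(R_N(t,s))=\mathsf Af(1)+(1-\mathsf A)\rho_N^{\otimes2}(f(R))+o(1).$$

*Proof.* For $u\in\{t,t+s\}$, let $i(u)=\min\{i:T_i>u\}$. We use two classical facts [5, Chapter III]. Almost surely, $V_\alpha$ jumps from strictly below $u$ to strictly above $u$. Its position before this jump, divided by $u$, has the $\mathrm{Beta}(\alpha,1-\alpha)$ law.

By (21), $i(u)/n_N$ is tight, and $(T_{i(u)-1},T_{i(u)})$ converges in law to the endpoints of this jump. In particular $P(i(t)=i(t+s))\to\mathsf A$.

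*Locating the process.* By Lemma 8 and (20), the total rescaled time spent outside cores during the first $t_0n_N$ periods tends to zero in probability. The core of block $i$ occupies a rescaled time interval whose endpoints differ from $T_{i-1}$ and $T_i$ by at most this total. So, with probability tending to one, $X(ue^{\gamma N})$ is within distance $\sqrt N$ of $Y^*_{i(u)}$. It remains to study $R(Y^*_{i(t)},Y^*_{i(t+s)})$.

*Decoupling depth from location.* Let $\Pi$ be the Lévy measure of $V_\alpha$. Take $g_N\in\mathcal G_N$, and pass to a subsequence along which $\rho_N(g_N)\to z$. By (16), the finite measures
$$n_N(1-e^{-x})E[g_N(Y^*);B\in dx]$$
have Laplace transforms converging to $z((\lambda+1)^\alpha-\lambda^\alpha)$ for $\lambda\ge0$. So they converge weakly to $z(1-e^{-x})\Pi(dx)$. Consequently, for each nondegenerate interval $D\subset(0,\infty)$ bounded away from zero,
$$\|P(Y^*\in\cdot\mid B\in D)-\rho_N\|_*\to0.\tag{22}$$

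For $\delta\in(0,1)$, let $\tilde B_i=B_i\wedge(t+s+1)$ and $\hat B_i=\delta\lfloor\tilde B_i/\delta\rfloor$. Replacing $B_i$ by $\tilde B_i$ does not change $i(u)$. Also,
$$E\sum_{i\le t_0n_N}(\tilde B_i-\hat B_i)\le t_0n_NE[B\wedge\delta]\le2t_0\delta\,n_N\Psi_N(1/\delta,1)\to2t_0\delta^{1-\alpha}.$$
Hence the indices $\hat\imath(u)$ defined from the $\hat B_i$ satisfy
$$\lim_{\delta\to0}\limsup_NP(\hat\imath(u)\ne i(u))=0.$$

Condition on all the $\hat B_i$. The indices $\hat\imath(u)$ are then fixed, and the $Y_i^*$ are independent. Each $\hat B_{\hat\imath(u)}$ takes one of finitely many positive values, so (22) applies to the conditional law of $Y^*_{\hat\imath(u)}$.

By (18), the conditional mean of $f(R(Y^*_{\hat\imath(t)},Y^*_{\hat\imath(t+s)}))$ is $\rho_N^{\otimes2}(f(R))+o(1)$ when the two indices differ. It is $f(1)$ when they agree. Let $N\to\infty$, then $\delta\to0$. ∎

**Proof of Theorem 3(a).** The number $r_*$ exists because $0<I<\log2$. For $r>r_*$, the binomial Chernoff bound gives
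$$\nu_N^{\otimes2}(R\ge r)\le e^{-NJ(r)}/q_N\to0.$$
By (17) and (18), $\rho_N^{\otimes2}(R\ge r)\to0$ for every $r>r_*$. Apply Proposition 10. ∎

## 6. Below the static threshold

Throughout §§6.1–6.4, we assume $b=h<\min(\beta,\beta_c)$, so that $I=b^2/2$. Put $v(\sigma)=e^{bH(\sigma)-Nb^2/2}$. In integrals over pairs, write $v'=v(\sigma')$, and similarly for other functions. Thus $\mathbb E[vv']=e^{Nb^2\xi(R)}$.

We use the standard bound $\pi^{\otimes2}(e^{aNR^2})\le(1-2a)^{-1/2}$ for $0\le a<\frac12$.

### 6.1 Truncation

Chen [10] proved overlap concentration up to $\beta_c$ for pure models. We need a truncated version, which has a short proof from Theorem 6.

**Lemma 11.** For every $\epsilon>0$ there are random sets $\mathcal S\subset\Sigma_N$ such that, for large $N$,
$$\mathbb E\pi(v1_{\mathcal S^c})\le e^{-cN},\qquad\mathbb E\pi^{\otimes2}(vv';\ \sigma\in\mathcal S,\ |R|>\epsilon)\le e^{-cN}.$$
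Consequently, $\pi^{\otimes2}(vv';|R|>\epsilon)\le e^{-cN}$ with probability at least $1-e^{-cN}$.

*Proof.* Fix $b'\in(b,\beta_c)$. The field $H^\sigma=H-\xi(R(\sigma,\cdot))H(\sigma)$ is independent of $H(\sigma)$. Define
$$\Theta_\sigma=N^{-1}\log\pi\big(\exp\{bH^\sigma+bb'N\xi(R(\sigma,\cdot))\}\big).$$
By symmetry, its mean $\bar\Theta_N$ does not depend on $\sigma$. Gaussian concentration gives $\mathbb P(|\Theta_\sigma-\bar\Theta_N|>\delta)\le2e^{-N\delta^2/2b^2}$. By independence,
$$\mathbb E\pi\big(H\ge b'N,\ \Theta_\sigma<\bar\Theta_N-\delta\big)\le2e^{-Nb'^2/2-N\delta^2/2b^2}.$$
On the other hand, Theorem 6 at $b'$ gives $w(b'N)=e^{-Nb'^2/2+o(N)}$ almost surely. So, with probability tending to one, some $\sigma$ has $H(\sigma)\in[b'N,b'N+1)$ and $\Theta_\sigma\ge\bar\Theta_N-\delta$. For such $\sigma$ we have $|N\Theta_\sigma-\log Z_N(b)|\le b$. Since $\delta$ is arbitrary,
$$\limsup_N\bar\Theta_N\le b^2/2.$$

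Now put $\vartheta=\epsilon^2/(4b^2)$ and $\delta=b(b'-b)\vartheta/4$, and let
$$\mathcal S=\{\sigma:\ \Theta_\sigma\le b^2/2+\delta,\ \ H(\sigma)\le N(b+b')/2\}.$$
Under the tilted law $v(\sigma)\,d\mathbb P$, the law of $\Theta_\sigma$ is unchanged and $H(\sigma)\sim\mathcal N(bN,N)$. This proves the first bound.

If $\sigma\in\mathcal S$ and $\xi(R(\sigma,\sigma'))\ge\vartheta$, then
$$bH(\sigma')\le bH^\sigma(\sigma')+bb'N\xi(R)-2\delta N.$$
So the $\pi$-integral of $v'$ over these $\sigma'$ is at most $e^{-\delta N}$. The pairs with $\xi(R)<\vartheta$ and $|R|>\epsilon$ contribute at most $2e^{Nb^2\vartheta-N\epsilon^2/2}=2e^{-N\epsilon^2/4}$ in expectation. This proves the second bound.

For the last assertion, the pairs with $\sigma\notin\mathcal S$ contribute at most $\pi(v1_{\mathcal S^c})\pi(v)$. Apply Markov's inequality to each factor, and to the contribution of the other pairs. ∎

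**Proof of Theorem 3(b).** By Lemma 11, Borel–Cantelli and (9), almost surely $\nu_N^{\otimes2}(|R|>\epsilon)\to0$ for every $\epsilon>0$. Apply (17), (18) and Proposition 10. ∎

### 6.2 The constant $K$

Under $v(\sigma)\,d\mathbb P$, the vector $(\Delta_i(\sigma))_i$ is Gaussian, with

- means $bN(\xi(1-2/N)-1)\to-2b\xi'(1)$;
- variances $2N(1-\xi(1-2/N))\to4\xi'(1)$;
- a common covariance $N(\xi(1-4/N)-2\xi(1-2/N)+1)\in[0,C/N]$.

It is therefore an i.i.d. Gaussian vector plus a common shift of variance $O(1/N)$. By Gaussian concentration,
$$\mathbb E\pi(v;\ \mathcal W(\mu_\sigma,\mu_*)>\epsilon)\le e^{-cN}.$$
By Borel–Cantelli and (9), almost surely $\nu_N[\kappa_m(\mu_\sigma)]\to\kappa_m(\mu_*)$. Since $\mu_*$ has negative mean, $W$ is finite, and $\kappa_m(\mu_*)$ decreases to $\kappa_\infty=E[(e_0+W)^\alpha-W^\alpha]>0$. So (13) gives $1/a_N\sim\Gamma(1-\alpha)\kappa_\infty q_N$.

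Put $\mathcal Z_N=w(bN)/\mathbb Ew(bN)$. Theorem 6 gives $w(bN)\sim(1-e^{-b})q_N$. The Gaussian density gives $\mathbb Ew(bN)\sim(1-e^{-b})/(b\sqrt{2\pi}\,r_N)$. Hence
$$r_N/a_N\sim K\mathcal Z_N\qquad\text{almost surely}.\tag{23}$$

### 6.3 The limit of $\mathcal Z_N$

Write $\mathcal Z_N=\pi(u)$, where $u=1_{bN\le H<bN+1}/\mathbb Ew(bN)$. Note that $u\le C\sqrt N\,v$.

The ratio of the standard bivariate Gaussian density with correlation $\rho$ to the product density is
$$(1-\rho^2)^{-1/2}\exp\Big(\frac{\rho xy}{1+\rho}-\frac{\rho^2(x-y)^2}{2(1-\rho^2)}\Big).$$
Take $\rho=\xi(R)$. We also have $\mathbb E[v'\mid H(\sigma)]=e^{b\rho H(\sigma)-Nb^2\rho^2/2}$. So, for $|\rho|\le\frac12$,
$$\mathbb E[uu']=e^{Nb^2\rho/(1+\rho)+O(|\rho|)},\qquad\mathbb E[uv']=e^{Nb^2(\rho-\rho^2/2)+O(|\rho|)}.\tag{24}$$

**The SK model.** Here $\rho=R^2$ and $b^2<\frac12$. On $\{R^2\le\frac12\}$, each of $\mathbb E[uu']$, $\mathbb E[uv']$ and $\mathbb E[vv']$ equals $e^{Nb^2R^2+O(NR^4+R^2)}$. Each is at most $Ce^{Nb^2R^2}$, which is uniformly integrable under $\pi^{\otimes2}$. The set $\{R^2>\frac12\}$ contributes an exponentially small amount, because $u\le C\sqrt Nv$.

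By the central limit theorem, all three $\pi^{\otimes2}$-averages tend to $(1-2b^2)^{-1/2}$. Thus
$$\mathbb E\big(\mathcal Z_N-Z_N(b)/\mathbb EZ_N(b)\big)^2\to0.\tag{25}$$
Aizenman, Lebowitz and Ruelle [1] proved that $Z_N(b)/\mathbb EZ_N(b)$ has a log-normal limit. In our normalization, which includes the diagonal couplings, this limit is $\mathcal Z$.

**The case $c_2=0$.** Here $|\xi(r)|\le|r|^3$. Fix $\epsilon\le\frac12$ with $b^2\epsilon\le\frac18$. On $\{|R|\le\epsilon\}$, (24) gives
$$\mathbb E[uu']\le e^{(Nb^2+C)|R|^3}\le Ce^{NR^2/8}.$$
The middle term tends to $1$ in $\pi^{\otimes2}$-probability, and the last term is uniformly integrable. With Lemma 11, we obtain
$$\mathbb E[\pi(u1_{\mathcal S})^2]\le1+o(1),\qquad\mathbb E\pi(u1_{\mathcal S^c})\to0.$$
Since $\mathbb E\pi(u)=1$, it follows that $\mathcal Z_N\to1$ in probability.

We now upgrade this to almost sure convergence. Let
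$$\varphi(x)=\operatorname{sech}(2bx),\qquad D_N=\log\big(r_N\,\pi(\varphi(H-bN))\big).$$
By Theorem 6, $D_N-\log\mathcal Z_N$ converges almost surely to a constant. So $D_N$ converges in probability to that constant, and it suffices to show that $D_N-\mathbb ED_N\to0$ almost surely.

Let $\langle\cdot\rangle$ denote averaging over independent samples from the probability measure proportional to $\varphi(H-bN)\pi$. View $D_N$ as a function of finitely many standard Gaussians representing $H$. Since $|\varphi'/\varphi|\le2b$,
$$|\nabla D_N|^2\le4b^2N\langle|R|^3\rangle.$$
The Gaussian $L^k$ Poincaré inequality gives $\|D_N-\mathbb ED_N\|_k\le C_k\||\nabla D_N|\|_k$.

Say that $\mathrm P(\theta)$ holds if $\|D_N-\mathbb ED_N\|_k=O(N^\theta)$ for every $k$. Then $\mathrm P(\frac12)$ holds. We claim that
$$\mathrm P(\theta)\ \Longrightarrow\ \mathrm P\big((3\theta'-1)/4\big)\qquad\text{for }0\le\theta<\theta'<1.$$
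Assume $\mathrm P(\theta)$. Tightness of $D_N$ gives $\mathbb ED_N=O(N^\theta)$. So $D_N\ge-N^{(\theta+\theta')/2}$ outside an event of superpolynomially small probability. For $r=N^{(\theta'-1)/2}$,
$$\mathbb E\pi^{\otimes2}(vv';\ r<|R|\le\epsilon)\le\pi^{\otimes2}(e^{NR^2/8};\ |R|>r)\le2e^{-N^{\theta'}/4}.$$
Also $r_N\varphi(H-bN)\le2\sqrt Nv$. By Markov's inequality and Lemma 11, outside an event of superpolynomially small probability,
$$\langle1_{|R|>r}\rangle\le4Ne^{-2D_N}\pi^{\otimes2}(vv';\ |R|>r)\le r^3.$$
Off that event $|\nabla D_N|^2\le8b^2Nr^3$, and always $|\nabla D_N|^2\le4b^2N$. This proves the claim.

Taking $\theta'=3/5$ gives $\mathrm P(1/5)$. Taking next $\theta'=1/4$ gives $\mathrm P(-1/16)$. By Borel–Cantelli, $D_N-\mathbb ED_N\to0$ almost surely. Hence $\mathcal Z_N\to1$ almost surely.

### 6.4 Proof of Theorem 2(a) and (b)

Theorem 1, (23) and §6.3 prove (a) conditionally on $H$, and the first assertion of (b). They also give both stated limits of $\bar S_N$ under the joint law of all the variables. It remains to condition on $Y$.

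A joint Laplace transform of $\bar S_N$ given $Y$ has the form
$$\Xi_N(Y)=\mathbb E\prod_{k\le t_0r_N}(1+\lambda_k\tau(Y_k))^{-1},$$
where the $\lambda_k\ge0$ are bounded and change value a bounded number of times.

The density of $H(\sigma)-bN$ at $x$ is at most $Cr_N^{-1}e^{-bx}$, so $\mathbb E[1\wedge\tau(\sigma)]\le C/r_N$. Therefore, for every path, deleting or altering $j$ factors changes $\Xi_N$ by at most $Cj/r_N$.

Delete the gap steps and the boundedly many periods in which $\lambda_k$ changes or the product ends. This changes $\Xi_N$ by $O(1/N)$. What remains is a function of $O(r_N/\ell)$ blocks, each of which can change it by $O(\ell/r_N)$. For independent blocks, the Efron–Stein inequality bounds its variance by $C\ell/r_N$, which is exponentially small.

By (19), Chebyshev's inequality and Borel–Cantelli, $\Xi_N(Y)-z_N\to0$ almost surely for a deterministic sequence $z_N$. Taking expectations shows that $z_N$ converges to the desired Laplace transform. Apply this to rational times and parameters, and use monotonicity as in §5.2. ∎

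### 6.5 Proof of Theorem 2(c)

Here $\beta_c<h<\beta$, so $I\ge h^2-F(h)>h^2/2$. Thus $r_N/a_N\to0$ almost surely, and Theorem 1 gives the claim. ∎

## 7. The Parisi measure: proof of Theorem 3(c)

Let $\alpha<1$. Fix $m$, and fix $p$ with $c_p\ne0$. Let $\varphi(x)=\operatorname{sech}(2bx)$ and $\psi(\sigma)=(\varphi'/\varphi)(H(\sigma)-hN)$. In this section, $\langle\cdot\rangle$ refers to the probability measure proportional to
$$\varphi(H(\sigma)-hN)\,k_m(\mu_\sigma)\,\pi(\sigma).\tag{26}$$
Since $\int\varphi'e^{-bx}dx=b\int\varphi e^{-bx}dx$, formula (5) gives, almost surely and uniformly in $g\in\mathcal G_N$,
$$\langle g\rangle=\nu_{N,m}(g)+o(1),\qquad\langle g\psi\rangle=b\,\nu_{N,m}(g)+o(1).\tag{27}$$
We compute $\mathbb E\langle H_p\rangle/N$ in two ways.

*By integration by parts.* Fix $\sigma$, and write $H_p=y\,R(\sigma,\cdot)^p+\tilde H_p$, where $y=H_p(\sigma)\sim\mathcal N(0,N)$ is independent of $\tilde H_p$. Every $\Delta_i(\sigma')$ is $(2p/N)$-Lipschitz in $y$. Also, $\log k_m$ is Lipschitz for $\mathcal W$. So the logarithm of the weight (26) at $\sigma'$ is Lipschitz in $y$, with derivative almost everywhere equal to
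$$c_pR(\sigma,\sigma')^p\psi(\sigma')+O(1/N).$$
The error is uniform over all realizations of the disorder. Integrating by parts in $y$ and summing over $\sigma$ gives
$$\frac1N\mathbb E\langle H_p\rangle=c_p\,\mathbb E\big\langle\psi(\sigma)-R(\sigma,\sigma')^p\psi(\sigma')\big\rangle+O(1/N).$$
By (27), applied to one replica at a time, and bounded convergence,
$$\frac1N\mathbb E\langle H_p\rangle=bc_p\big(1-\mathbb E\nu_{N,m}^{\otimes2}(R^p)\big)+o(1).\tag{28}$$

*By large deviations.* Let $x_p=bc_p(1-\int r^p\,d\mu_b^{\rm P})$. By (2) and Chernoff's bound, almost surely $G_b(|H_p/N-x_p|>\delta)$ is exponentially small for every $\delta>0$.

By (5) and the bound $\varphi(x)\le2e^{bx}$, the normalized measure (26) is at most $e^{o(N)}G_b$. The variable $\max_\sigma|H_p(\sigma)|/N$ is almost surely bounded in $N$, and is bounded in $L^2$. It follows that $\mathbb E\langle H_p\rangle/N\to x_p$.

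Comparing with (28), we obtain, for every $m$,
$$\mathbb E\nu_{N,m}^{\otimes2}(R^p)\to\int r^p\,d\mu_b^{\rm P}.$$
By (17), (18) and bounded convergence, $\mathbb E\rho_N^{\otimes2}(R^p)$ has the same limit. Proposition 10 now gives the moment formula. For generic models, these moments determine the limiting law. ∎
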